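\documentclass[11pt, reqno]{amsart}

\usepackage{amsfonts,amssymb,amsthm,amsmath,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\Sp}{\mathbb{S}^3}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\genus}{\operatorname{genus}}

\begin{document}
\title{Minimal equatorial fillings of every genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $g\geq 1$ we find an embedded non-orientable minimal surface in $\mathbb{S}^3$ of genus $g$ and area less than $6\pi$ whose boundary is a great circle. Its Euler number is $0$ when $g$ is even and $2$ when $g$ is odd. This supplies all the genera, and the one Euler number, missing from a recent construction of J. Bernstein and D. Ketover, and it disproves four of their conjectures. In particular, a great circle bounds an embedded minimal punctured Klein bottle.
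\end{abstract}
\maketitle

\section{Introduction}

The simplest models for a boundary singularity of a minimal hypersurface in $\R^4$ are cones over minimal surfaces in $\Sp$ bounded by a great circle. Write
\[
\Sp=\{(z,w)\in\mathbb{C}^2 : |z|^2+|w|^2=1\},\qquad C=\Sp\cap\{w=0\}.
\]
By a \emph{filling} we mean a compact, connected, smoothly embedded minimal surface in $\Sp$ with boundary $C$.

In 1979, R. Hardt and L. Simon \cite{HS} proved that the only orientable fillings are hemispheres. A non-orientable filling $\Sigma$ has two basic invariants. Its \emph{genus} is its number of cross-caps. Its \emph{Euler number} $e(\Sigma)$ is the linking number of $C$ with the inner boundary of a collar of $C$ in $\Sigma$. Reflecting $\Sigma$ by $w\mapsto\overline w$ reverses the sign of $e(\Sigma)$, and a theorem of H. Whitney (see Section 5 in \cite{BK}) gives
\begin{equation}\label{whitney}
e(\Sigma)\equiv 2\genus(\Sigma) \pmod 4 .
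\end{equation}

In 1970, B. Lawson \cite{L} showed that closed orientable surfaces of every genus embed minimally in $\Sp$. The same paper contains a filling of genus one, the Lawson M\"obius band. R. Hardt and H. Rosenberg \cite{HR} asked in 1990 whether there are other non-orientable fillings. This was answered by J. Bernstein and D. Ketover (Theorem 1.3 in \cite{BK}):

\begin{thm}[Bernstein-Ketover (2026)]\label{bk}
For each $k\geq1$ and each odd $m\geq 3$ there is a non-orientable filling $\tilde\xi_{k,m}$ of genus $mk+1$ and Euler number $2(k+1)$.
\end{thm}

These surfaces miss the genera $2,3,5,9,\dots,2^N+1,\dots$, and their Euler numbers are at least $4$. Bernstein-Ketover conjectured that genus two and Euler number zero do not occur for non-orientable fillings. In \cite{BKindex} they excluded genus two among fillings of Morse index two.

We prove that the analog of Lawson's theorem holds with no exceptions:

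\begin{thm}\label{main}
For every integer $g\geq1$ there is an embedded non-orientable minimal surface $\Sigma_g\subset\Sp$ with the following properties:
\begin{enumerate}[(i)]
\item $\partial\Sigma_g=C$.
\item $\genus(\Sigma_g)=g$. Moreover $e(\Sigma_g)=0$ if $g$ is even and $e(\Sigma_g)=2$ if $g$ is odd.
\item $\operatorname{Area}(\Sigma_g)<6\pi$.
\item $\Sigma_g$ contains half of a great circle meeting $C$ orthogonally, and is invariant under the rotation by $\pi$ about it.
\item $\operatorname{Area}(\Sigma_g)\to6\pi$ as $g\to\infty$. In fact, for each $a<6\pi$ the fillings of area at most $a$ have only finitely many topological types.
\end{enumerate}
\end{thm}

By (v), the constant in (iii) is optimal. Combined with \cite{BK,BKindex}, the theorem determines the possible genera for each small Euler number:

\begin{cor}\label{geography}
Every positive integer is the genus, and every even integer is the Euler number, of some non-orientable filling. If $g\geq 1$ and $|e|\leq4$, there is a non-orientable filling of genus $g$ and Euler number $e$ if and only if
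\[
e\equiv 2g \pmod 4\quad\text{and}\quad |e|\leq g+1 .
\]
\end{cor}

We do not determine the possible genera when $|e|\geq 6$. Theorem \ref{main} also disproves the conjectures numbered 7.2--7.5 in \cite{BK}:

\begin{cor}\label{conjectures}
The following hold:
\begin{enumerate}
\item For large odd $m$, the surface $\tilde\xi_{1,m}$ does not have least area among fillings of genus $m+1$.
\item There is a filling which is a punctured Klein bottle.
\item There are fillings of infinitely many genera with Euler number $2$.
\item There are non-orientable fillings of infinitely many genera with Euler number $0$.
\end{enumerate}
\end{cor}

Let us outline the proof. Take a hemisphere bounded by $C$ and a great sphere crossing it at right angles along half of a great circle. Their union has area $6\pi$. The crossing can be smoothed in two ways, and switching between them at $g$ points produces a surface of genus $g$ and smaller area. The positions of the switches range over a $g$-simplex, over which we run a min-max argument.

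The main difficulty is that min-max limits may lose genus. We therefore measure a family only by those members whose necks are not too small. A degree argument shows that there always are such members. If all minimal surfaces at the resulting critical level had the wrong topology, then decreasing a penalized area would shrink a neck on each nearly critical surface without raising its area. This would lower the critical level, which is impossible.

Min-max over isotopies goes back to L. Simon and F. Smith (see \cite{CD}). The strategy of prescribing the genus by means of a family that cannot be pinched to lower genus is due to A. Chu, Y. Li and Z. Wang \cite{CLW}. Our family is analogous to the smoothings of two great spheres used by Chu \cite{Chu}. Those works concern closed surfaces, and the fixed boundary theory of C. De Lellis and J. Ramic \cite{DR} requires the curve to lie on the boundary of a convex domain. We thus argue directly, with no surgeries and no almost minimizing property.

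Several other ideas are borrowed. The role of $6\pi$ as a threshold for embeddedness was found by Bernstein-Ketover \cite{BKwillmore}, using the monotonicity formula of T. Ekholm, B. White and D. Wienholtz \cite{EWW}. Reading off the genus from the intersections with an axis of symmetry follows D. Hoffman, M. Traizet and B. White \cite{HTW}. The penalization is modeled on B. White's strong minimax property \cite{Wminimax} and on its version in a flat neighborhood by D. Inauen and A. Marchese \cite{IM}.

The paper is arranged as follows. Section \ref{sweepsection} constructs the family and shows that its necks cannot all be shrunk. Section \ref{stationarysection} proves compactness for almost stationary surfaces of area below $6\pi$. Section \ref{topologysection} shows that no topology is lost in a limit unless a neck shrinks. Theorem \ref{main} and its corollaries are proved in Section \ref{mainsection}, and Section \ref{questionsection} lists some open problems.

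\section{The sweepout}\label{sweepsection}

Throughout we fix $g\geq1$, and we set $e_g=0$ if $g$ is even and $e_g=2$ if $g$ is odd. We write $|\Sigma|$ for the area of $\Sigma$.

\subsection{Set up}
We use the coordinates
\[
z=\sin t+i\cos t\sin s,\qquad w=e^{i\phi}\cos t\cos s,\qquad |s|,|t|\leq\tfrac{\pi}{2},
\]
in which the metric is $dt^2+\cos^2t\,(ds^2+\cos^2 s\,d\phi^2)$. The rotation
\[
c(z,w)=(\overline z,\overline w)
\]
sends $(t,s,\phi)$ to $(t,-s,-\phi)$. Its axis $F$ meets $C$ at $p_\pm=(\pm1,0)$. These two points divide $F$ into the arcs
\[
\gamma=\{s=0,\ \phi=0\},\qquad \gamma^*=\{s=0,\ \phi=\pi\}.
\]

A \emph{spanning surface} is a compact, connected, embedded topological surface with boundary $C$ which has finite area and is smooth away from $p_\pm$. The following definitions apply equally to $C^1$ surfaces with boundary $C$.

A function or vector field depending on $(z,\phi)$, $|z|<1$, is \emph{twisted} if it changes sign when $\phi$ increases by $2\pi$. The number of times a loop in $\Sp\setminus C$ crosses a spanning surface $\Sigma$ has the parity of its linking number with $C$. Hence there is a twisted function $\sigma_\Sigma$ with values $\pm1$ which is locally constant off $\Sigma$ and jumps across $\Sigma$. We call it the \emph{sign} of $\Sigma$. There are two choices of it, and we regard the choice as part of the surface.

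Let $\nu$ be the twisted unit normal pointing into $\{\sigma_\Sigma=-1\}$. If $Y$ is a bounded twisted $C^1$ vector field with bounded divergence, then cutting off near $C$ gives
\begin{equation}\label{divthm}
\int_{\Sp}\sigma_\Sigma\dv Y=2\int_\Sigma Y\cdot\nu .
\end{equation}
We write $\Sigma_n\to\Sigma$ if the surfaces converge as varifolds and their signs converge in $L^1$.

We call $\Sigma$ \emph{symmetric} if
\begin{equation}\label{symmetric}
\sigma_\Sigma(\overline z,-\phi)=-\sigma_\Sigma(z,\phi).
\end{equation}
A symmetric surface is $c$-invariant. It contains $\gamma$, since its sign cannot be constant near a point of $\gamma$. Near an interior point of $\gamma^*$, on the other hand, $c$ preserves the sides of $\Sigma$. Thus a symmetric $C^1$ surface meets the interior of $\gamma^*$ orthogonally. It does so in finitely many points, since $\gamma^*$ leaves $p_\pm$ in the direction of the outer conormal.

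\subsection{The initial family}
Let
\[
\Delta=\{b\in\R^g:-\tfrac\pi2<b_1<\dots<b_g<\tfrac\pi2\},\qquad q_b(t)=\varepsilon\prod_{i=1}^g(t-b_i),
\]
where $\varepsilon>0$ is small. For $b\in\Delta$, let $S_b$ be the closure of the set of points of $\Sp\setminus C$ where
\begin{equation}\label{model}
s\cos\tfrac\phi2-q_b(t)\sin\tfrac\phi2=0 .
\end{equation}

\begin{lemma}\label{modellemma}
For $\varepsilon$ small enough the following hold:
\begin{enumerate}
\item $S_b$ is a symmetric non-orientable spanning surface of genus $g$ and Euler number $e_g$.
\item $S_b\cap F$ consists of $\gamma$ and $g$ further points, and $S_b/c$ is a disk.
\item $S_b$ depends continuously on $b$, and $A_0:=\sup_{b\in\Delta}|S_b|<6\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Regard $\zeta=q_b(t)+is$ as a function on the disk $|z|<1$. Equation \eqref{model} says that $\zeta e^{-i\phi/2}$ is real. Thus $S_b\setminus C$ is the graph $e^{i\phi}=\zeta/\overline\zeta$ together with the whole $\phi$-circle over each of the $g$ zeros of $\zeta$. These zeros are nondegenerate, so $S_b$ is a disk blown up at $g$ points, that is, a disk with $g$ cross-caps. It is smooth along $C\setminus\{p_\pm\}$, because $\phi$ is a smooth function of $(s,t)$ up to $|s|=\pi/2$. Its Euler number is the winding number of $\zeta/\overline\zeta$ near $|z|=1$, which is $2\sum_i\operatorname{sgn}q_b'(b_i)=e_g$. Its sign is that of the left side of \eqref{model}, so \eqref{symmetric} holds. This proves (1).

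The surface meets the interior of $\gamma^*$ exactly where $q_b=0$. The quotient $S_b/c$ is a connected surface with boundary $\gamma\cup(C/c)$, and
\[
1-g=\chi(S_b)=2\chi(S_b/c)-(1+g).
\]
Hence $\chi(S_b/c)=1$, which proves (2).

For (3) we integrate the inequality $1\leq|\nabla^{S_b}t|+|\nu\cdot\partial_t|$ over $S_b$. By the coarea formula,
\[
\int_{S_b}|\nabla^{S_b}t|=\int_{-\pi/2}^{\pi/2}L(q_b(t))\cos t\,dt ,
\]
where $L(\lambda)$ is the length of the arc $s=\lambda\tan(\phi/2)$, $|s|\leq\pi/2$, in the unit two-sphere. This arc is monotone in $s$ and in $\phi$, and
\[
\sqrt{1+(s')^2}\leq1+|s'|-\tfrac12\min(1,|s'|).
\]
For small $\lambda\neq0$, the arc passes over the interval $\frac12\sqrt{|\lambda|}\leq\pi-\phi\leq\sqrt{|\lambda|}$, and $|s'|\geq1$ there. Therefore $L(\lambda)\leq3\pi-\frac14\sqrt{|\lambda|}$.

Next, the projection of $S_b$ to the $(s,\phi)$-sphere has Jacobian $|\nu\cdot\partial_t|/\cos^2t$. Almost every point has at most $g$ preimages. The image lies in $\{|s|\leq\varepsilon\pi^g|\tan(\phi/2)|\}$, which has area $O(\varepsilon|\log\varepsilon|)$. Altogether,
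\[
|S_b|\leq6\pi-\frac{\sqrt\varepsilon}{4}\int_{-\pi/2}^{\pi/2}\prod_i|t-b_i|^{1/2}\cos t\,dt+O(\varepsilon|\log\varepsilon|).
\]
The integral has a positive minimum over $b\in\overline\Delta$, so $A_0<6\pi$ for small $\varepsilon$. The same two estimates show that the area of $S_b$ near $p_\pm$ is uniformly small. Away from $p_\pm$ the surface varies smoothly with $b$, and continuity follows.
\end{proof}

\subsection{Neck size}
Let $\mathcal G$ be the identity component of the group of smooth diffeomorphisms of $\Sp$ which commute with $c$ and preserve $C$. Its elements fix $p_\pm$ and preserve $\gamma$ and $\gamma^*$. Set
\[
\mathcal S=\{\psi(S_b):\psi\in\mathcal G,\ b\in\Delta\}.
\]
Every $\Sigma\in\mathcal S$ satisfies (1) and (2) of Lemma \ref{modellemma}. Let $p_0=p_-,p_1,\dots,p_g,p_{g+1}=p_+$ be the points of $\Sigma\cap\gamma^*$, in order. We regard them as \emph{marked points} of the disk $\Sigma/c$. The \emph{neck size} of $\Sigma$ is
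\[
\rho(\Sigma)=\inf_G\operatorname{diam}(\partial G),
\]
where $G\subset\Sigma/c$ runs over the closed topological disks containing at least two marked points. The diameter is measured in $\Sp/c$. Clearly
\begin{equation}\label{lipschitz}
\rho(\psi(\Sigma))\leq\operatorname{Lip}(\psi)\,\rho(\Sigma)\quad\text{for }\psi\in\mathcal G .
\end{equation}
We also have
\begin{equation}\label{boundary}
\rho(S_b)\to0\quad\text{as }b\to\partial\Delta .
\end{equation}
Indeed, the equations $\phi=\pi-|s|$ and $s\tan(|s|/2)=q_b(t)$ define an arc in $S_b$, parameterized by $t$, which passes through all the marked points. If $b$ is near $\partial\Delta$, then its portion between some two consecutive marked points has small diameter. We may take $G$ to be a thin neighborhood of the image of this portion in $S_b/c$.

A \emph{sweepout} is a family $\Sigma_b=\psi_b(S_b)$, $b\in\Delta$, of surfaces of area at most $A_0$, where $\psi_b\in\mathcal G$ is continuous in $b$ for the smooth topology and is the identity for $b$ outside a compact subset of $\Delta$. We choose the signs to depend continuously on $b$.

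\begin{prop}\label{degree}
Every sweepout contains a surface with $\rho(\Sigma_b)\geq\pi/(g+1)$.
\end{prop}

\begin{proof}
Let $\Sigma\in\mathcal S$ and $D=\Sigma/c$. Let $\tau\in(-\pi/2,\pi/2)$ be a regular value of $t|_\Sigma$. The level set $\{t=\tau\}$ in $D$ avoids $p_1,\dots,p_g$, which are critical points of $t$ by symmetry. It is a compact one-manifold with exactly two endpoints, one on $\gamma$ and one on $C/c$. Hence it contains a unique arc $\alpha_\tau$. This arc divides $D$ into a lower part containing $p_-$ and an upper part containing $p_+$.

The arcs $\alpha_\tau$ are disjoint and their endpoints are ordered by $\tau$, so the lower parts increase with $\tau$. Since regular values are dense, for each $i$ there is a unique $\beta_i(\Sigma)\in[-\pi/2,\pi/2]$ such that $p_i$ lies above $\alpha_\tau$ for $\tau<\beta_i$ and below $\alpha_\tau$ for $\tau>\beta_i$. In particular $\beta_0=-\pi/2$ and $\beta_{g+1}=\pi/2$.

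In a sweepout, a small change of $b$ preserves both the regularity of a given $\tau$ and the side of $\alpha_\tau$ on which $p_i$ lies. So the map
\[
b\mapsto(\beta_1(\Sigma_b),\dots,\beta_g(\Sigma_b))
\]
is continuous. On $S_b$, each value $\tau\notin\{b_1,\dots,b_g\}$ is regular and has a connected level set, so $\beta_i(S_b)=b_i$. The map is thus the identity outside a compact subset of $\Delta$. By degree theory its image contains $\Delta$. Choose $b$ so that the numbers $\beta_0,\dots,\beta_{g+1}$ of $\Sigma=\Sigma_b$ are equally spaced.

Suppose that a closed disk $G\subset D$ contains $p_i$ and $p_j$ with $i<j$. For each regular $\tau\in(\beta_i,\beta_j)$ the arc $\alpha_\tau$ separates these points, so it meets $G$. Since it also meets $\partial D$, it meets $\partial G$. As $t$ is $1$-Lipschitz on $\Sp/c$, we obtain $\operatorname{diam}(\partial G)\geq\beta_j-\beta_i\geq\pi/(g+1)$.
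\end{proof}

\section{Almost stationary surfaces}\label{stationarysection}

We write $\delta\Sigma(X)=\int_\Sigma\dv_\Sigma X$ and $\|X\|=\sup(|X|+|\nabla X|)$. The min-max argument will produce surfaces satisfying
\begin{equation}\label{almost}
|\delta\Sigma_n(X)|\leq H\int_{\Sigma_n}|X|+\epsilon_n\|X\|,
\end{equation}
where $H\geq0$ and $\epsilon_n\to0$ do not depend on $X$. Because $X$ may oscillate on very small scales, this is much stronger than a bound on the first variation of the limit.

\subsection{Integrality}

\begin{prop}\label{closure}
Let $U\subset\R^3$ be an open set with a smoothly converging sequence of metrics. Let $\Omega_n\subset U$ have smooth boundaries $\Sigma_n$ in $U$, with locally bounded areas, which satisfy \eqref{almost} in the $n$-th metric for all $X\in C^1_c(U)$. Suppose that $\Sigma_n\to V$ as varifolds and that $\Omega_n\to\Omega$ in $L^1_{loc}$. Then $V$ is integral. Up to an $\mathcal H^2$-null set, its multiplicity is odd exactly on the reduced boundary of $\Omega$.
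\end{prop}

When $\epsilon_n=0$ this is due to W. Allard \cite{A1} and B. White \cite{Wchains}. Compactness under errors of this weaker kind has also been studied by G. De Philippis, L. Gennaioli, A. Pigati and F. Rindler. We give a complete proof, whose first step is Allard's strong constancy lemma (\cite{A3}, see also \cite{DDG}).

For a smooth surface $\Sigma$ properly embedded in a Euclidean ball $B$, set
\[
\mathbf s(\Sigma,B)=\sup\{\delta\Sigma(X):X\in C^1_c(B),\ |\nabla X|\leq1\}.
\]
This quantity scales like area.

\begin{lemma}\label{plane}
Suppose that $\mathbf s(\Sigma_n,B_1)\to0$ and that $\Sigma_n$ converges in $B_1$ to the plane $\{x_3=0\}$ with constant multiplicity $\theta$. Then $\theta$ is an integer. If $\Sigma_n=\partial\Omega_n$ and $\Omega_n\to\Omega$, then $\theta$ is odd exactly when $\Omega$ is a half-ball.
\end{lemma}

\begin{proof}
Let $D$ be the disk of radius $1/2$ in the plane. Let $\eta(x_3)$ be a cutoff supported in $(-1/2,1/2)$ and equal to $1$ on $[-1/4,1/4]$. For $y\in D$ put
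\[
u_n(y)=\sum_{(y,x_3)\in\Sigma_n}\eta(x_3).
\]
By the area formula, $u_n\to\theta$ weakly as measures. Write $\nu=(\nu',\nu_3)$. For $Y\in C^1_c(D;\R^2)$ we have
\[
\dv_{\Sigma_n}(\eta Y)=\eta|\nu_3|\dv Y+O(|\nu'|\,\|Y\|).
\]
Since $\int_{\Sigma_n}|\nu'|\to0$ on compact sets, it follows that $|\int u_n\dv Y|\leq o(1)\sup|\nabla Y|$. By the Hahn-Banach theorem, $\nabla u_n=\dv M_n$ for matrix-valued measures $M_n$ whose masses tend to zero.

We claim that $u_n\to\theta$ in measure. After a mollification which changes $u_n$ by $o(1)$ in $L^1_{loc}$, we may assume that $u_n$ and $M_n$ are smooth. For $\varphi\in C^\infty_c(D)$,
\[
\varphi u_n=\Delta^{-1}\dv\dv(\varphi M_n)+\Delta^{-1}\dv(u_n\nabla\varphi-M_n\nabla\varphi),
\]
where $\Delta^{-1}$ is the Newtonian potential on $\R^2$. The first term tends to zero as a distribution. It also tends to zero in measure, by the weak $L^1$ estimate for singular integrals. The second term is the convolution of a bounded sequence in $L^1$, with supports in a fixed compact set, with a locally integrable kernel. So it is precompact in $L^1_{loc}$, and its limit must be $\varphi\theta$. This proves the claim.

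Outside a set of measure $o(1)$, the original function $u_n(y)$ is the number of points of $\Sigma_n$ on the segment $\{y\}\times(-1/2,1/2)$. This number therefore equals $\theta$ for most $y$, and both assertions follow.
\end{proof}

Call $x$ a \emph{doubling point} of a Radon measure $\mu$ on $\R^3$ if
\[
0<\mu(B_{3r}(x))\leq81\,\mu(B_r(x))
\]
along a sequence $r\to0$. Almost every point is a doubling point. Indeed, at any other point $\mu(B_r(x))=O(r^4)$, whereas $\liminf_{r\to0} r^{-3}\mu(B_r(x))>0$ for $\mu$-almost every $x$.

The next lemma rules out diffuse limits. We write $\nu_E$ for the projection of $\nu$ to a subspace $E$.

\begin{lemma}\label{diffuse}
Let $E\subset\R^3$ be a linear subspace of dimension at most two. There is no sequence of smooth surfaces $\Sigma_n$, properly embedded in $B_2$ and meeting $B_1$, such that $|\Sigma_n|\to0$ and
\[
\mathbf s(\Sigma_n,B_2)+\int_{\Sigma_n}|\nu_E|=o(|\Sigma_n\cap B_1|).
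\]
\end{lemma}

\begin{proof}
We use descending induction on $\dim E$. Suppose that such a sequence exists. By the Hahn-Banach theorem there are measures $\mu_n$ on $B_2$, of mass $o(|\Sigma_n\cap B_1|)$, which dominate the measure $|\nu_E|\,d\mathcal H^2$ on $\Sigma_n$ and satisfy $|\delta\Sigma_n(X)|\leq\int|\nabla X|\,d\mu_n$. The Besicovitch covering theorem gives points $x_n\in\Sigma_n\cap B_1$ and numbers $\eta_n\to0$ with
\[
\mu_n(B_r(x_n))\leq\eta_n|\Sigma_n\cap B_r(x_n)|\quad\text{for all }r\leq1 .
\]

Fix $\theta\in(0,1)$. Let $r_n>0$ be the least radius with $|\Sigma_n\cap B_{r_n}(x_n)|\leq\theta\pi r_n^2$. It exists because $\Sigma_n$ has density one at $x_n$ and $|\Sigma_n|\to0$. Rescale $B_{r_n}(x_n)$ to $B_1$. The rescaled surfaces $\Sigma_n'$ have $\mathbf s(\Sigma'_n,B_1)\to0$. They subconverge to a stationary varifold $V$ in $B_1$ whose planes contain $E$ and which satisfies
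\[
\|V\|(B_1)\leq\theta\pi,\qquad\|V\|(\overline B_r)\geq\theta\pi r^2\quad\text{for }r<1.
\]
The monotonicity identity holds for general stationary varifolds. It shows that both inequalities are equalities, and that $x\in P$ for $V$-almost every point-plane pair $(x,P)$.

If $\dim E=2$, then $V$ is supported in $E$. By the constancy theorem it is $E$ with multiplicity $\theta$, which contradicts Lemma \ref{plane}.

If $\dim E<2$, then $\|V\|(E)=0$ by monotonicity. So $\|V\|$ has a doubling point $x\in B_{1/2}\setminus E$. Put $E'=E+\R x$. On $B_{3r}(x)$ we have $|\nu_{E'}|=O(r)$ for $V$-almost every plane, and monotonicity gives $\|V\|(B_{3r}(x))\leq36\theta\pi r^2$. Now let $\theta\to0$. For each $\theta$ choose a sufficiently small doubling radius $r$, and then a sufficiently large $n$. Rescale $\Sigma_n'\cap B_{2r}(x)$ to $B_2$, and rotate so that $E'$ is a fixed subspace. The resulting sequence contradicts the lemma for $E'$.
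\end{proof}

\begin{proof}[Proof of Proposition \ref{closure}]
The varifold $V$ has mean curvature bounded by $H$, so its density exists everywhere. Fix $x\in U$, and use linear coordinates in which the limit metric is Euclidean at $x$. A vector field supported in $B_{2r}(x)$ with $|\nabla X|\leq1$ has $|X|\leq2r$. Hence \eqref{almost} and a comparison of the metrics give
\begin{equation}\label{rescaled}
\limsup_{n\to\infty}\mathbf s(\Sigma_n,B_{2r}(x))\leq O(r)\,\|V\|(B_{3r}(x)).
\end{equation}
If $x$ were a doubling point of density zero, then a diagonal sequence of rescalings would contradict Lemma \ref{diffuse} with $E=0$. So the density is positive almost everywhere, and $V$ is rectifiable by Allard's rectifiability theorem \cite{A1}.

At $\|V\|$-almost every point, the blow-up of $V$ is a plane with constant multiplicity. The blow-up of $\Omega$ there is a half-space if the point lies on the reduced boundary, and is empty or all of $\R^3$ otherwise. By \eqref{rescaled}, Lemma \ref{plane} applies to a diagonal sequence of rescalings, and gives the integrality and the parity at such points. Finally, $\|V\|$ dominates the perimeter measure of $\Omega$ by lower semicontinuity, so these points include almost all of the reduced boundary.
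\end{proof}

\subsection{Regularity below $6\pi$}
Let $\mathcal V_H$ be the set of integral varifolds $V$ in $\Sp$ such that $\|V\|(C)=0$, the support of $V$ contains $C$, and
\[
|\delta V(X)|\leq H\int|X|\,d\|V\|\quad\text{for all $X$ tangent to $C$.}
\]
We use Allard's interior and boundary regularity theorems in the following form.

\begin{thm}[Allard \cite{A1,A2}]\label{allard}
Fix $H\geq 0$.
\begin{enumerate}
\item A varifold in $\mathcal V_0$ is a smooth embedded surface of multiplicity one near each point of $\Sp\setminus C$ of density $1$. Near each point of $C$ of density $1/2$, it is such a surface with boundary $C$.
\item Suppose that the mass measures of $V_n\in\mathcal V_H$ converge to the area measure of a filling $\Sigma$. Then for large $n$, $V_n$ is the normal graph over $\Sigma$, with multiplicity one, of a section $v_n$ vanishing on $C$, and $v_n\to0$ in $C^1$. If $H=0$ the convergence is smooth.
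\end{enumerate}
\end{thm}

\begin{prop}\label{regularity}
Let $\Sigma_n$ be spanning surfaces of bounded area which satisfy \eqref{almost} for all smooth $X$ tangent to $C$. After passing to a subsequence, the following hold:
\begin{enumerate}
\item $\Sigma_n$ converges as a varifold to some $V\in\mathcal V_H$. The signs converge in $L^1$ to a twisted function which jumps exactly where $V$ has odd multiplicity.
\item If $H=0$ and $\lim|\Sigma_n|<6\pi$, then $\Sigma_n$ converges to a filling.
\end{enumerate}
\end{prop}

\begin{proof}
The limits exist by compactness for varifolds and for $BV$ functions, and Proposition \ref{closure} applies in small balls of $\Sp\setminus C$. A twisted function with values $\pm1$ must jump near each point of $C$, so $C$ lies in the support of $V$. Let $d$ be the distance to $C$, and cut off the field $d\,\nabla d$ at scale $\epsilon$. The result has size $O(\epsilon)$ and bounded derivative, and its divergence is at least $1$ on every plane based on $C$. Letting $\epsilon\to0$ gives $\|V\|(C)=0$. This proves (1).

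For (2), let $a<6\pi$ be the mass of $V$. Given $p\in\Sp$, put $X_p=\cot(d_p/2)\nabla d_p$, where $d_p$ is the distance to $p$. For every plane $P$ based away from $p$,
\begin{equation}\label{conformal}
\dv_PX_p=\frac{2\cos d_p-(1+\cos d_p)|\nabla^Pd_p|^2}{1-\cos d_p}\geq-1 .
\end{equation}
If $p\in C$, the radial fields about $p$ are tangent to $C$. So the monotonicity formula holds at $p$, and cutting off $X_p$ near $p$ gives
\begin{equation}\label{bdrydensity}
4\pi\,\Theta(V,p)\leq a<6\pi .
\end{equation}

Let $V'$ be a tangent cone at $p\in C$, and let $\ell$ be the tangent line to $C$. Then $V'$ is stationary for fields tangent to $\ell$. The sum of $V'$ and its rotation by $\pi$ about $\ell$ is therefore a stationary integral cone, of density less than $3$ at the vertex and hence everywhere. By \cite{AA}, its link is a finite geodesic net with integer multiplicities. The same then holds for the link of $V'$. This link has length less than $3\pi$, and away from the two poles on $\ell$ it is balanced with valence at most $5$, counted with multiplicity.

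The cone $V'$ is a limit of rescalings of the $\Sigma_n$. By a diagonal choice, Proposition \ref{closure} applies to these rescalings locally in $\R^3\setminus\ell$. So there is a twisted function with values $\pm1$ which jumps exactly across the faces of $V'$ of odd multiplicity. It follows that the valence is odd at the poles, and is $2$ or $4$ elsewhere.

Four unit vectors in a plane with sum zero form two opposite pairs. The link thus splits into great circles and an odd number of half great circles joining the poles. As its length is less than $3\pi$, it is a single half great circle. Hence $\Theta(V,p)=1/2$, and near $C$ the varifold $V$ is a smooth surface with boundary.

Now let $p\notin C$, and let $X_p^\perp$ be the component of $X_p$ normal to $C$. Including the boundary term, \eqref{conformal} gives
\[
4\pi\,\Theta(V,p)\leq a+\int_C|X_p^\perp| .
\]
The same computation gives equality for the hemisphere bounded by $C$ which contains $p$. So the integral equals $2\pi$, and $\Theta(V,p)<2$. The link of a tangent cone at $p$ then has length less than $4\pi$, and its valences are even and less than $4$. It is a single great circle, so $V$ is smooth at $p$.

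Finally, \eqref{conformal} shows that the component containing $C$ has area at least $2\pi$, and that a closed component would have area at least $4\pi$. Hence $V$ is connected.
\end{proof}

Part (2) is a varifold version of the embeddedness results for branched immersions in Section 2 of \cite{BKwillmore}. Together with Theorem \ref{allard}, it gives:

\begin{cor}\label{compact}
For each $a<6\pi$, the fillings of area at most $a$ form a compact set in the smooth topology.
\end{cor}

\section{Genus and Euler number of limits}\label{topologysection}

\begin{prop}\label{topology}
Let $\Sigma$ be a compact, connected, embedded $C^1$ surface with boundary $C$. Suppose that $\Sigma_n\in\mathcal S$ converge to $\Sigma$, and that $\rho(\Sigma_n)\geq r>0$ for all $n$. Then $\Sigma$ is non-orientable of genus $g$, and $e(\Sigma)=e_g$.
\end{prop}

\begin{proof}
We copy a fine cell decomposition of $\Sigma$ onto $\Sigma_n$. Note that $\Sigma$ is symmetric. Fix $h>0$ much smaller than $r$.

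\emph{Step 1: Walls.} Approximate $\Sigma$ in $C^1$ by a smooth symmetric surface $\Sigma'$ with boundary $C$, and extend $\Sigma'$ slightly across $C$ to a $c$-invariant surface $\Sigma^+$. Short integral curves of a smooth invariant line field transverse to $\Sigma$ give a $c$-equivariant interval bundle $\Pi:U\to\Sigma^+$ with fibers shorter than $h$. If the approximation is close enough, $\Sigma$ is a section over $\Sigma'$ which avoids the endpoints of the fibers.

Choose a smooth decomposition of $\Sigma'/c$ into closed disks of diameter less than $h$ such that:
\begin{itemize}
\item no interior edge contains $p_\pm$ or an isolated fixed point of $c$;
\item each cell meets the boundary in an arc or not at all;
\item each boundary vertex lies on exactly one interior edge, which is orthogonal to the boundary and ends at an interior vertex;
\item the cells meeting $C/c$ lift to a collar of $C$.
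\end{itemize}
Lift the interior edges to $\Sigma'$. Merge the two lifts of each edge ending on $\gamma$ into one edge, and prolong each edge ending on $C$ slightly into $\Sigma^+$. For each resulting edge $I$, we call the rectangle $\Pi^{-1}(I)$ a \emph{wall}. The sides of the walls form a finite $c$-invariant graph $Z$ which is disjoint from $F\cup C$. The surface $\Sigma$ crosses each fiber over a vertex in $\Sigma'$ once, transversally, and misses the rest of $Z$.

\emph{Step 2: General position.} We claim that for large $n$, after moving $\Sigma_n$ by an element of $\mathcal G$ near the identity, it meets each edge of $Z$ transversally and in the same number of points as $\Sigma$ does.

Since $c$ acts freely near $Z$, there is a family $\psi_y\in\mathcal G$, with $y$ in a small Euclidean ball and $\psi_0$ the identity, such that $y\mapsto\psi_y^{-1}(x)$ is a submersion for each $x\in Z$. Fix an edge of $Z$. Let $N_n(y)$ be the number of its intersections with $\psi_y(\Sigma_n)$, which are transverse for almost every $y$. The corresponding number for $\psi_y(\Sigma)$ is a constant $N\in\{0,1\}$.

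By the coarea formula, the average of $N_n$ against a smooth compactly supported probability density is the integral over $\Sigma_n$ of a fixed continuous function of position and tangent plane. This average tends to $N$ by varifold convergence. If $N=1$, convergence of the signs also shows that $N_n$ is odd outside a set of measure $o(1)$. In either case $N_n=N$ with probability tending to one, which proves the claim.

By a further small perturbation we may assume that $\Sigma_n$ is transverse to the walls. Along $\gamma\cup C$ this is automatic, since these curves lie in $\Sigma_n$ and cross the walls transversally. At all other points of the walls $c$ acts freely. After these changes we still have $\rho(\Sigma_n)\geq r/2$.

\emph{Step 3: Comparing the cells.} Each wall now meets $\Sigma_n$ in a compact one-manifold with exactly two endpoints, which therefore contains a unique arc. If the wall crosses $\gamma$, then $c$ reverses this arc, so the arc passes through the point of $\gamma$ on the wall.

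Let $\Gamma_n\subset\Sigma_n$ be the union of these arcs and $C$, and let $\Gamma\subset\Sigma'$ be the corresponding graph. The natural isomorphism $\Gamma\to\Gamma_n$ extends to an equivariant homeomorphism of regular neighborhoods. Indeed, in both surfaces the edges at a vertex have the cyclic order of the walls around the fiber, and the two sides of an edge correspond to the two sides of its wall.

The graph $(\Gamma_n\cup\gamma)/c$ is connected and contains the boundary of the disk $\Sigma_n/c$. Its faces are thus disks, bounded by the simple cycles which correspond to the cells of $\Sigma'/c$. These cycles have diameter at most $3h<\rho(\Sigma_n)$. Hence each face contains at most one marked point.

It follows that the preimage of a face in $\Sigma_n$ consists of one or two disks, with one possible exception. The face might border $\gamma$ and contain one of $p_1,\dots,p_g$, in which case its preimage is a M\"obius band. Such a face does not contain $p_\pm$, so it does not meet $C/c$. The boundary of the band then lies in a ball disjoint from $C$, namely the part of $U$ over the lifted cell. So it does not link $C$. But it is homotopic in the band to twice the core. The core has odd linking number with $C$, because a push-off of it crosses $\Sigma_n$ once. This contradiction excludes the exception.

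Thus $\Sigma'$ and $\Sigma_n$ are both obtained from the regular neighborhoods by attaching disks, and $\Gamma\to\Gamma_n$ extends to a homeomorphism $\Sigma'\to\Sigma_n$. The inner boundary of the collar in Step 1 is a cycle of $\Gamma$. It is homotopic to its image in $\Gamma_n$ within walls that miss $C$. The Euler numbers therefore agree as well.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{mainsection}

\subsection{Penalized area}
Let $\mathbf H$ be the completion, in the Sobolev norm $H^3$, of the smooth twisted functions with compact support in $\Sp\setminus C$. Kato's inequality and the embeddings $H^1\subset L^6$ and $W^{1,6}\subset L^\infty$ on $\Sp$ give
\begin{equation}\label{sobolev}
\sup(|\omega|+|\nabla\omega|)\leq C_0\|\omega\|_{\mathbf H}.
\end{equation}
Integrable twisted functions embed in the dual Hilbert space, whose norm we denote by $\|\cdot\|_*$.

Let $\mathcal B$ be the $L^1$ closure of the set of signs of symmetric spanning surfaces of area at most $6\pi$. It is compact in $L^1$, and so $\|\cdot\|_*$ induces the $L^1$ topology on it. For $\Lambda\geq0$ and $\xi\in\mathcal B$, define
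\[
E_\xi(\Sigma)=|\Sigma|+\Lambda\|\sigma_\Sigma-\xi\|_*^2 .
\]
Its first variation along a field $X$ tangent to $C$ is
\[
\delta E_\xi(\Sigma)(X)=\delta\Sigma(X)+\int_\Sigma h\,X\cdot\nu,
\]
where $h\in\mathbf H$ represents the functional $4\Lambda(\sigma_\Sigma-\xi)$.

Let $\mathcal X$ be the space of smooth $c$-equivariant vector fields tangent to $C$. The \emph{slope} of $E_\xi$ at $\Sigma\in\mathcal S$ is
\[
|\nabla E_\xi|(\Sigma)=\sup\{\delta E_\xi(\Sigma)(X):X\in\mathcal X,\ \|X\|\leq1\}.
\]
Averaging $X$ over $c$ does not change $\delta E_\xi(\Sigma)(X)$. So for every $X$ tangent to $C$,
\begin{equation}\label{slopebound}
|\delta\Sigma(X)|\leq4C_0\Lambda\|\sigma_\Sigma-\xi\|_*\int_\Sigma|X|+|\nabla E_\xi|(\Sigma)\,\|X\| .
\end{equation}

For $X\in\mathcal X$ put $\Phi_X(p)=(p+X(p))/|p+X(p)|$. If $\|X\|$ is below an absolute constant, then $\Phi_X\in\mathcal G$ and $\operatorname{Lip}(\Phi_X)\leq2$. If also $|\Sigma|\leq6\pi$, Taylor expansion gives
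\begin{equation}\label{taylor}
\begin{gathered}
\|\sigma_{\Phi_X(\Sigma)}-\sigma_\Sigma\|_*\leq C_1\|X\|,\\
|E_\xi(\Phi_X(\Sigma))-E_\xi(\Sigma)-\delta E_\xi(\Sigma)(X)|\leq C_1(1+\Lambda)\|X\|^2 ,
\end{gathered}
\end{equation}
with $C_1$ an absolute constant. For the area this holds because the Jacobian of $\Phi_X$ involves only $X$ and $\nabla X$. For the penalty, one integrates $\omega\in\mathbf H$ over the region swept out by $\Phi_{uX}(\Sigma)$, $0\leq u\leq1$, and uses \eqref{sobolev}.

\begin{lemma}\label{step}
Given $\kappa>0$ and $\Lambda\geq0$, the following holds for all sufficiently small $\tau>0$. Let $\{\Sigma_b\}$ be a sweepout, and let $\xi_b\in\mathcal B$ be continuous in $b$ with $E_{\xi_b}(\Sigma_b)\leq A_0$ for all $b$. Suppose that $|\nabla E_{\xi_b}|(\Sigma_b)>\kappa$ on a compact set $Q\subset\Delta$. Then there is a sweepout $\{\Phi_{X_b}(\Sigma_b)\}$ with $\|X_b\|\leq\tau$, on which $E_{\xi_b}$ has not increased for any $b$ and has dropped by at least $\kappa\tau/2$ for $b\in Q$.
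\end{lemma}

\begin{proof}
Cover $Q$ by finitely many open sets, on each of which a fixed $X_j\in\mathcal X$ with $\|X_j\|\leq1$ satisfies $\delta E_{\xi_b}(\Sigma_b)(X_j)<-\kappa$. Choose continuous functions $\varphi_j\geq0$, compactly supported in these sets, whose sum $\varphi$ is at most $1$ and equals $1$ on $Q$. Put $X_b=\tau\sum_j\varphi_j(b)X_j$. By \eqref{taylor}, the change in $E_{\xi_b}$ is at most
\[
-\kappa\tau\varphi+C_1(1+\Lambda)\tau^2\varphi^2\leq-\tfrac12\kappa\tau\varphi
\]
for small $\tau$. The new areas are at most $A_0$, since area is bounded by $E_{\xi_b}$.
\end{proof}

\subsection{The penalized area near a filling}
Fix $W<6\pi$, and let $\mathcal K$ be the set of symmetric fillings of area $W$. It is compact by Corollary \ref{compact}. In this subsection we assume that it is non-empty.

\begin{lemma}\label{calibration}
There is a constant $C_2$ such that
\[
|\Sigma|\geq W-C_2\|\sigma_\Sigma-\sigma_M\|_*\quad\text{for all }\Sigma\in\mathcal S\text{ and }M\in\mathcal K .
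\]
\end{lemma}

\begin{proof}
We construct a smooth twisted field $Y$ on $\Sp\setminus C$ such that $|Y|\leq1$, $Y=\nu$ on $M$, and $\dv Y=0$ near $C$. Then $\dv Y\in\mathbf H$, and \eqref{divthm} gives
\[
2|\Sigma|-2W\geq\int_{\Sp}(\sigma_\Sigma-\sigma_M)\dv Y .
\]
The construction is uniform over the compact set $\mathcal K$, so this proves the lemma.

Let $d$ be the distance to $C$ and let $\theta=\arg z$. Near $C$, the surface $M$ is a graph $\phi=\phi_0(d,\theta)$, where $\phi_0$ is smooth up to $d=0$. Put $u=\phi-\phi_0$, so that $|\nabla u|=(1+o(1))/d$. The level sets of $u$ are rotated copies of $M$, hence minimal. Thus the unit two-form $\Omega=*\,\mathrm{d}u/|\mathrm{d}u|$ is closed.

Integrating $\Omega$ along the normal geodesics issuing from $C$ gives a one-form $\alpha$ with $\mathrm{d}\alpha=\Omega$ and $|\alpha|\leq(1+o(1))d$. There is no contribution from $C$, because $\Omega$ is bounded. Since $e(M)$ is even, $\cos(u/2)$ is a well-defined twisted function near $C$. Consider the closed twisted form
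\[
\mathrm{d}\big(\cos\tfrac u2\;\alpha\big)=\cos\tfrac u2\;\Omega-\tfrac12\sin\tfrac u2\;\mathrm{d}u\wedge\alpha .
\]
The two terms on the right are orthogonal, and $|\mathrm{d}u\wedge\alpha|\leq1+o(1)$. So this form has norm at most one near $C$. Up to an overall sign, its dual vector field equals $\nu$ on $M$. We obtain $Y$ by patching this field, with a cutoff, to any extension of $\nu$ of length at most one away from $C$.
\end{proof}

For $\Lambda>0$, let $\mathcal B_\Lambda$ be the compact set of $\xi\in\mathcal B$ such that
\[
\dist(\xi,\mathcal K):=\min_{M\in\mathcal K}\|\xi-\sigma_M\|_*\leq1/\Lambda .
\]
A sequence $\Sigma_n\in\mathcal S$ is \emph{critical for} $\xi\in\mathcal B_\Lambda$ if there are $\xi_n\to\xi$ in $\mathcal B_\Lambda$ with
\[
E_{\xi_n}(\Sigma_n)\leq W+1/\Lambda\quad\text{and}\quad|\nabla E_{\xi_n}|(\Sigma_n)\to0 .
\]

\begin{prop}\label{unique}
If $\Lambda$ is large enough, then for each $\xi\in\mathcal B_\Lambda$ all critical sequences for $\xi$ converge to one and the same $C^1$ surface. This surface has the topological type and the Euler number of a member of $\mathcal K$.
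\end{prop}

\begin{proof}
Let $\Sigma_n$ be critical for $\xi$, and put $y_n=\Lambda\|\sigma_{\Sigma_n}-\xi_n\|_*$. Lemma \ref{calibration} gives $y_n^2\leq1+C_2(y_n+1)$. Hence $y_n\leq C_3$, with $C_3$ independent of $\Lambda$. By \eqref{slopebound} and Proposition \ref{regularity}, each subsequential limit $(V,\sigma)$ of the surfaces and their signs satisfies
\begin{equation}\label{multiplier}
V\in\mathcal V_{4C_0C_3},\qquad\|V\|(\Sp)\leq W+1/\Lambda,\qquad\Lambda\|\sigma-\xi\|_*\leq C_3 .
\end{equation}

Suppose that the proposition fails for a sequence of pairs $(\Lambda,\xi)$ with $\Lambda\to\infty$. After passing to a subsequence, $\xi\to\sigma_M$ for some $M\in\mathcal K$. For any choice of limits $(V,\sigma)$ as above, we then have $\sigma\to\sigma_M$ in $L^1$. Since $\|V\|$ dominates the area measure of the jump set of $\sigma$, any weak limit of $\|V\|$ dominates the area measure of $M$. By \eqref{multiplier} the two are equal.

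By Theorem \ref{allard}, for large $\Lambda$ each such $V$ is the graph over $M$ of a section $v\nu$, where $v=0$ on $C$ and $v\to0$ in $C^1$. The function $\sigma$ is the sign of this graph. The graph has the topological type and Euler number of $M$. So the failure must be that there are two distinct limits $v_0$ and $v_1$, with signs $\sigma_0$ and $\sigma_1$.

Both limits are critical points of $E_\xi$. Here the penalty term in the first variation passes to the limit because, by \eqref{divthm}, it equals $\frac12\int\sigma_\Sigma\dv(hX)$. Let $\mathcal A(v)$ be the area of the graph of $v\nu$, and let $J(x,u)$ be the volume density in normal coordinates about $M$. Define $T_vf\in\mathbf H^*$ by
\[
(T_vf)(\omega)=2\int_M(\omega J)(x,v(x))\,f(x).
\]
Testing the two Euler-Lagrange equations with $f=v_1-v_0$ gives
\begin{equation}\label{el}
\mathcal A'(v_i)f+2\Lambda\langle\sigma_i-\xi,T_{v_i}f\rangle_*=0,\qquad i=0,1 .
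\end{equation}
We have $\sigma_1-\sigma_0=\int_0^1T_{v_0+uf}f\,du$, so \eqref{sobolev} implies
\[
\|T_{v_i}f-(\sigma_1-\sigma_0)\|_*=O(\|f\|_{L^2}^2).
\]
Since the graphs are small in $C^1$, we also have
\[
(\mathcal A'(v_1)-\mathcal A'(v_0))f\geq\tfrac12\|\nabla f\|_{L^2}^2-O(\|f\|^2_{L^2}).
\]
Subtracting the two equations \eqref{el} and using \eqref{multiplier}, we obtain
\[
\tfrac12\|\nabla f\|^2_{L^2}+2\Lambda\|\sigma_1-\sigma_0\|_*^2\leq C_4\|f\|^2_{L^2},
\]
with $C_4$ independent of $\Lambda$.

By Rellich's theorem, $f/\|f\|_{L^2}$ subconverges in $L^2$ to some $f_\infty\neq0$ as $\Lambda\to\infty$. Then $(\sigma_1-\sigma_0)/\|f\|_{L^2}$ converges to $T_0f_\infty$, and the last inequality forces $T_0f_\infty=0$. This says that $\int_M\omega f_\infty=0$ for all $\omega\in\mathbf H$, which is a contradiction.
\end{proof}

\subsection{The min-max argument}
For $0<r\leq\pi/(g+1)$, define
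\[
W(r)=\inf_{\text{sweepouts}}\ \sup\{|\Sigma_b|:\rho(\Sigma_b)\geq r\},\qquad W=\sup_rW(r).
\]
By Proposition \ref{degree} the inner supremum is over a non-empty set. Hence $0\leq W\leq A_0<6\pi$. Let $\mathcal K$ be the set of symmetric fillings of area $W$.

\begin{prop}\label{minmax}
Some member of $\mathcal K$ is non-orientable of genus $g$ and has Euler number $e_g$.
\end{prop}

\begin{proof}
Suppose not. Fix $\Lambda$ as in Proposition \ref{unique}, with $W+1/\Lambda<6\pi$. If $\mathcal K$ is empty, we take $\mathcal B_\Lambda=\emptyset$ and $\dist(\cdot,\mathcal K)=\infty$. We choose all constants first, and the sweepout last.

\emph{Step 1: Away from $\mathcal K$.} There is $\kappa>0$ such that the slope of the area exceeds $\kappa$ at every $\Sigma\in\mathcal S$ with
\[
\big||\Sigma|-W\big|\leq\kappa\quad\text{and}\quad\dist(\sigma_\Sigma,\mathcal K)\geq\frac1{2\Lambda}.
\]
Otherwise, by \eqref{slopebound} without the penalty and Proposition \ref{regularity}, a sequence of such surfaces would converge to a member of $\mathcal K$. Choose $\tau$ as in Lemma \ref{step} for $\kappa$ and the unpenalized area, with $C_1\tau\leq1/(2\Lambda)$. Set
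\[
\eta=\min\{\kappa,\ \kappa\tau/4,\ 1/\Lambda\},
\]
and fix $r$ with
\begin{equation}\label{choice}
W(r)>W-\eta .
\end{equation}

\emph{Step 2: Near $\mathcal K$.} Let $m(\xi)=\inf_{\mathcal S}E_\xi$, which is continuous in $\xi$. We claim that there are $\epsilon,\kappa'>0$ such that, whenever $\xi\in\mathcal B_\Lambda$, $\Sigma\in\mathcal S$ and $E_\xi(\Sigma)\leq W+\eta$,
\begin{align}
E_\xi(\Sigma)<m(\xi)+\epsilon&\quad\Longrightarrow\quad\rho(\Sigma)<r,\label{low}\\
E_\xi(\Sigma)\geq m(\xi)+\epsilon&\quad\Longrightarrow\quad|\nabla E_\xi|(\Sigma)>\kappa'.\label{high}
\end{align}

If no $\epsilon$ works in \eqref{low}, there are $\xi_n\to\xi$ and $\Sigma_n$ as above with $\rho(\Sigma_n)\geq r$ and $E_{\xi_n}(\Sigma_n)-m(\xi_n)\to0$. By \eqref{taylor} the slopes tend to zero, so the sequence is critical for $\xi$. Propositions \ref{unique} and \ref{topology} then show that a member of $\mathcal K$ is non-orientable with genus $g$ and Euler number $e_g$. This is contrary to our assumption.

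With $\epsilon$ fixed, suppose that no $\kappa'$ works in \eqref{high}. Then some $\xi$ with $m(\xi)+\epsilon\leq W+\eta$ has a critical sequence whose limit satisfies $E_\xi\geq m(\xi)+\epsilon$. A minimizing sequence for $E_\xi$ is also critical, and its limit satisfies $E_\xi=m(\xi)$. This contradicts Proposition \ref{unique}, and the claim is proved.

Choose $\tau'$ as in Lemma \ref{step} for $\kappa'$ and $\Lambda$, and choose an integer $N$ with $N\kappa'\tau'/2>6\pi$.

\emph{Step 3: Deforming a sweepout.} Let $r'=2^{-N-1}r$. Since $W(r')\leq W$, there is a sweepout with $|\Sigma_b|\leq W+\eta$ whenever $\rho(\Sigma_b)\geq r'$. Let $P$ be the closure of $\{b:\rho(\Sigma_b)\geq r'\}$. By \eqref{boundary} it is a compact subset of $\Delta$, and $|\Sigma_b|\leq W+\eta$ on $P$.

Apply Lemma \ref{step} to the unpenalized area, with step $\tau$ and
\[
Q=\Big\{b\in P:|\Sigma_b|\geq W-\eta,\ \dist(\sigma_{\Sigma_b},\mathcal K)\geq\frac1{2\Lambda}\Big\}.
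\]
Call the result $\{\Sigma_b'\}$, and put $\xi_b=\sigma_{\Sigma_b'}$. Let $P'=\{b\in P:\xi_b\in\mathcal B_\Lambda\}$, which is compact. By \eqref{taylor} and the choice of $\tau$ and $\eta$,
\begin{equation}\label{dropped}
|\Sigma'_b|\leq W-\eta\quad\text{for }b\in P\setminus P'.
\end{equation}

Now keep $\xi_b$ fixed, and note that $E_{\xi_b}(\Sigma_b')=|\Sigma_b'|$. Apply Lemma \ref{step} to $E_{\xi_b}$, with step $\tau'$, a further $N$ times. Each time let $Q$ be the set of $b\in P'$ at which the current value of $E_{\xi_b}$ is at least $m(\xi_b)+\epsilon$. This is allowed by \eqref{high}. Call the final sweepout $\{\Sigma_b''\}$. There are three cases.
\begin{itemize}
\item If $b\in P'$, then $E_{\xi_b}(\Sigma_b'')<m(\xi_b)+\epsilon$ by the choice of $N$. So $\rho(\Sigma''_b)<r$ by \eqref{low}.
\item If $b\notin P$, then $\rho(\Sigma_b'')<2^{N+1}r'=r$ by \eqref{lipschitz}.
\item If $b\in P\setminus P'$, then $|\Sigma_b''|\leq E_{\xi_b}(\Sigma_b'')\leq|\Sigma_b'|\leq W-\eta$ by \eqref{dropped}.
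\end{itemize}
Hence $W(r)\leq W-\eta$, which contradicts \eqref{choice}.
\end{proof}

The surface given by Proposition \ref{minmax} satisfies items (i)--(iii) of Theorem \ref{main}. It is symmetric, which gives (iv). Item (v) follows from Corollary \ref{compact}. This completes the proof of Theorem \ref{main}.

\subsection{The corollaries}

\begin{proof}[Proof of Corollary \ref{geography}]
The existence statements follow from Theorems \ref{bk} and \ref{main} and the reflection $w\mapsto\overline w$. In particular, the surfaces $\tilde\xi_{1,m}$ and their reflections realize $e=\pm4$ for every even $g\geq4$.

By \eqref{whitney}, the only pairs left to exclude are $(g,e)=(2,\pm4)$. For this we use the two-piece property from Section 2 of \cite{BKindex}: a great sphere containing $C$ cuts every non-orientable filling into exactly two components. We then count as in Section 3 of that paper. The nodal graph of $\operatorname{Re}w$ has two faces, and it has at least $2|e|$ vertices on $C$, each of valence at least three. Euler's inequality gives $2-|e|\geq1-g$, that is, $|e|\leq g+1$.
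\end{proof}

\begin{proof}[Proof of Corollary \ref{conjectures}]
Items (2)--(4) are contained in Theorem \ref{main}. By Theorem 1.3 in \cite{BK}, the surfaces $\tilde\xi_{1,m}$ converge as varifolds to Lawson's immersed band $\overline\tau_{1,4}$, whose area is
\[
2\pi\int_0^{\pi/2}\sqrt{\sin^2y+16\cos^2y}\,dy>8\pi .
\]
Since $|\Sigma_{m+1}|<6\pi$, item (1) follows.
\end{proof}

\section{Questions}\label{questionsection}

The bound $|e|\leq g+1$ holds for every non-orientable filling. So Corollary \ref{geography} lists all pairs $(g,e)$ that occur with $g\leq4$, and the first undecided pair is $(5,6)$.

\begin{question}
Which genera occur for a given Euler number $e$ with $|e|\geq6$?
\end{question}

The shape of the sweepout suggests the following, which our argument does not prove.

\begin{question}
Do the surfaces $\Sigma_g$ converge, as $g\to\infty$, to the union of a hemisphere and a great sphere meeting it at right angles?
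\end{question}

In view of Corollary \ref{conjectures}, one may also ask for a corrected form of the least area conjecture in \cite{BK}.

\begin{question}
Is there, up to isometry, exactly one filling of genus $g$ with area less than $6\pi$?
\end{question}

\end{document}
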